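\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Ls}{\mathscr L}
\newcommand{\As}{\mathscr A}
\newcommand{\Ms}{\mathscr M}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Zb}{\mathbf Z}
\newcommand{\ub}{\mathbf u}
\newcommand{\mf}{\mathfrak m}
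\newcommand{\sN}{\mathsf N}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} \emph{#2}:}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\title[Stable manifolds of Keller-Segel singularities]{Stable manifolds of multi-bubble singularities of the two dimensional Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At a blowup point of the parabolic-elliptic Keller-Segel system in the plane, collapsing stationary states collide along a critical point of a logarithmic energy. We prove that the positive initial data producing a given family of nondegenerate critical points form a nonempty embedded $C^1$ manifold. Its codimension is the number of bubbles, minus one, plus the sum of the indices of the critical points. For two colliding bubbles this is the codimension two predicted by Collot, Ghoul, Masmoudi and Nguyen. For masses up to $32\pi$, the whole phase space is partitioned into at most seven such manifolds. We also show that every critical point, degenerate or not, is realised by a solution. No symmetry or smallness is assumed. The main tool is an estimate for the adjoint linearised flow which is uniform in the scales of the bubbles.
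\end{abstract}

\maketitle

\section{Introduction}

This paper describes how the initial data of
\begin{equation}\label{KS}
\pa_tu=\Delta u-\na\cdot(u\na\Phi_u),\qquad \na\Phi_u=\na G*u,\qquad G(x)=-\frac1{2\pi}\ln|x|,\qquad x\in\R^2,
\end{equation}
are organised according to the singularity they produce. All solutions are nonnegative.

\subsection{Origin of the problem}

The mass $M=\int u$ is conserved. The stationary state $U=8(1+|x|^2)^{-2}$ has mass $8\pi$, and every solution with $M>8\pi$ blows up at a finite time $T$ \cite{BDP,Wei}. Herrero and Vel\'azquez \cite{HV} found a solution in which one copy of $U$, a \emph{bubble}, collapses. Rapha\"el and Schweyer \cite{RS} proved radial stability of this regime. Collot, Ghoul, Masmoudi and Nguyen computed the spectrum of the linearised operator in self-similar variables \cite{CGMN1}, with the classification of singularities as a stated goal, and deduced nonradial stability \cite{CGMN2}. Mizoguchi \cite{Miz} showed that there is no other radial blowup; see also \cite{BC}.

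Without symmetry there are other singularities. By work of Suzuki \cite{Suz1,Suz2}, each blowup point carries a mass in $8\pi\mathbb N$. Simultaneous blowup at several points was constructed in \cite{BDPM}. Seki, Sugiyama and Vel\'azquez \cite{SSV} formally derived collisions of several bubbles, and a collision of two was constructed in \cite{CGMN3}. It is conjectured in \cite[Section 1.2]{CGMN3} that this collision persists on a Lipschitz manifold of codimension one among data even in both variables, and with codimension two in general. To our knowledge, the exact codimension was not known for any singularity with more than one bubble.

\subsection{Main results}

We call \emph{equilibrium} a critical point $Z=(Z_1,\dots,Z_N)\in(\R^2)^N$, $N\geq1$, of
$$E(z)=\frac14\sum_j|z_j|^2-4\sum_{j<k}\ln|z_j-z_k|.$$
Up to scaling, these are the relative equilibria of identical point vortices. Translations are eigenvectors of $D^2E(Z)$ with eigenvalue $\frac12$, and we set
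$$\ind Z=\#\{\text{positive eigenvalues of }D^2E(Z)\}-2 .$$
We say that $Z$ is \emph{nondegenerate} if the kernel of $D^2E(Z)$ is spanned by the infinitesimal rotation $Z^\perp$. A \emph{pattern} is a family $\Zb=(Z^1,\dots,Z^K)$ of equilibria, and $N$ then denotes its total number of points. A solution \emph{blows up with pattern $\Zb$} if it has exactly $K$ blowup points $x^1,\dots,x^K$ and, for each $i$,
$$(T-t)\,u\big(x^i+\sqrt{T-t}\,z,t\big)\rightharpoonup8\pi\sum_j\delta_{Z^i_j}\quad\text{vaguely as }t\to T.$$

Our phase space is the set $\Xc_M$ of continuous functions $u_0$ of mass $M$ such that $\jp x^5u_0$ is bounded above and below by positive constants, where $\jp x=\sqrt{1+|x|^2}$. For the norm $\sup\jp x^5|u_0|$, it is an open subset of a closed affine hyperplane in a Banach space. Let $\Wc_\Zb\subset\Xc_M$ be the set of data blowing up with pattern $\Zb$, up to a rotation of each $Z^i$.

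\begin{theorem}[Stable manifolds]\label{th:main}
Let $\Zb$ be a pattern of nondegenerate equilibria and $M>8\pi N$. Then $\Wc_\Zb$ is a nonempty embedded $C^1$ submanifold of $\Xc_M$, and
$$\operatorname{codim}\Wc_\Zb=N-1+\sum_{i=1}^K\ind Z^i .$$
The blowup time and the (locally labelled) blowup points are $C^1$ functions on $\Wc_\Zb$.
\end{theorem}

Existence does not require nondegeneracy.

\begin{theorem}[Every pattern occurs]\label{th:exist}
Let $\Zb$ be any pattern, $M>8\pi N$, and let $x^1,\dots,x^K$ be distinct points. There is a smooth datum of mass $M$ whose solution blows up at these points with pattern $\Zb$. It can be taken either in $\Xc_M$ or with compact support.
\end{theorem}

Theorem \ref{th:main} concerns all solutions with a given pattern, so its proof needs a description of arbitrary singularities. We derive it along the way.

\begin{proposition}\label{pr:all}
Every blowup solution with datum in $L^1\cap L^\infty$ has a pattern, with $8\pi N<M$. To each $Z^i_j$ correspond a centre $x_j(t)=x^i+\sqrt{T-t}\,(Z^i_j+o(1))$ and a scale $\lambda_j(t)$ such that
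$$\lambda_j^2u(x_j+\lambda_j\,\cdot\,,t)\to U\ \text{ in }C^\infty_{\rm loc},\qquad \ln\frac{\sqrt{T-t}}{\lambda_j}\sim\sqrt{|\ln(T-t)|}.$$
\end{proposition}

Here and below $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. With the computations of Appendix \ref{ap:ex} we obtain:

\begin{corollary}[Phase portrait up to mass $32\pi$]
For $8\pi<M\le32\pi$, the space $\Xc_M$ is the disjoint union of the following $C^1$ submanifolds. Each is nonempty exactly when $M>8\pi N$.
\begin{center}
\begin{tabular}{lcc}
Singularity & $N$ & Codimension\\\hline
one bubble&1&0\\
two bubbles at distinct points&2&1\\
collision of two bubbles&2&2\\
three bubbles at distinct points&3&2\\
collision of two bubbles, and a third one elsewhere&3&3\\
collision of three aligned bubbles&3&4\\
collision along an equilateral triangle&3&5
\end{tabular}
\end{center}
For any $M>8\pi N$, the collision of $N$ aligned bubbles has codimension $2N-2$. The collision along a regular $N$-gon has codimension $3N-4$ if $2\le N\le6$, and $2N+1$ if $N\ge8$.
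\end{corollary}

\begin{remark}
The third line is the codimension conjectured in \cite{CGNote}, obtained here for positive data of fixed mass. For even data the codimension is one, see Remark \ref{rk:sym}. We do not determine the behaviour on the two sides of that hypersurface. Nor do we prove that $\Wc_\Zb$ is a manifold for degenerate patterns, such as the regular heptagon.
\end{remark}

\begin{remark}[Method]
Let $8\pi+\mu_j$ and $I_j$ be the mass and the second moment of a bubble in self-similar variables. The eigenvalues close to $1$ and $0$ found in \cite{CGMN1} correspond to $I_j-4\mu_j$ and $\mu_j$. We control these quantities by moment identities, without an approximate solution. To compare different solutions we use the adjoint linearised equation. For it, the functions $a\cdot x+b|x|^2$ are exact solutions modulo constants, whatever $u$ is. This allows a Schauder estimate that is uniform in $\lambda_j$, proved by scaling in the manner of Simon \cite{Sim}. Backward uniqueness then carries the unstable directions to $t=0$. This last device is classical, and was used in \cite{CS} for smooth equilibria of the Keller-Segel system.
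\end{remark}

Section \ref{sec:pre} collects facts on concentration. Section \ref{sec:dyn} contains the nonlinear analysis and the proofs of Proposition \ref{pr:all} and Theorem \ref{th:exist}. The linear analysis is done in Section \ref{sec:adj}, and Theorem \ref{th:main} is proved in Section \ref{sec:man}.

\section{Concentration of mass}\label{sec:pre}

Solutions have data in $L^1\cap L^\infty$ of mass at most $M$, and constants may depend on $M$. By the standard local theory, solutions are smooth and positive for $t>0$, the time $T$ is lower semicontinuous, and the flow depends smoothly on the datum before $T$. Let $\chi$ be a radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$, and let $\chi_\rho=\chi(\cdot/\rho)$. Symmetrisation gives
\begin{equation}\label{weak}
\frac d{dt}\int u\varphi=\int u\Delta\varphi-\frac12\iint K_\varphi\,uu=O(\|D^2\varphi\|_\infty),\quad K_\varphi(x,x')=\frac{(\na\varphi(x)-\na\varphi(x'))\cdot(x-x')}{2\pi|x-x'|^2}.
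\end{equation}
In particular $u(t)$ has a weak limit $u(T)$. We recall the $\e$-regularity lemma, see \cite{SS,LSV}.

\begin{lemma}\label{le:eps}
There is $\e_*>0$ such that, if $\e=\sup_{[-1,t_1]}\int_{B_1}u\le\e_*$, then $\|u(t)\|_{C^l(B_{1/2})}\le C_l\e$ for $-\frac12\le t\le t_1$. This holds for $-1\le t\le t_1$ if $\|u(-1)\|_{C^{l+1}(B_1)}$ is at most $1$ and is added to $\e$.
\end{lemma}

Indeed, if $u$ were large, point selection and rescaling would give a solution with $u(0,0)=1$ and $u\le4$ on a unit cylinder. Its drift is locally bounded in terms of $M$, so the local maximum estimate gives $1\lesssim\e_*$. Once $u$ is bounded, linear theory applies.

A \emph{limit flow} $(\mf_t)$ is a vague limit, locally uniform in time, of solutions. By \eqref{weak}, any sequence of solutions or of limit flows subconverges to a limit flow, and the mass of $\mf_t$ is constant. After the initial time, the convergence is locally smooth away from the atoms of mass at least $\e_*$. The following lemma is a version of Suzuki's scaling argument \cite{Suz1,Suz2}.

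\begin{lemma}\label{le:atoms}
Let $\mf$ be a limit flow on an interval $J$.
\begin{itemize}
\item[(i)] If $\mf_0=m\delta_0$, then $\int|x|^2d\mf_t=4m(1-\frac m{8\pi})t$.
\item[(ii)] Atoms have mass $8\pi$ at interior times of $J$, and at least $8\pi$ at its right endpoint.
\item[(iii)] If $J=(-\infty,0]$ and $\mf_0=m\delta_0$, then $\mf_{-1}=8\pi\sum_j\delta_{z_j}$, where $(z_j)$ lies in a compact set of configurations of distinct points which depends only on $M$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), use \eqref{weak} with $\varphi=|x|^2\chi_R$. The kernel $K_\varphi$ is bounded uniformly in $R$, equals $1/\pi$ on $B_R\times B_R$, and vanishes at infinity. Pass to the limit flow, then let $R\to\infty$. For (ii), zoom in parabolically at the atom and apply (i); the second moment must be nonnegative.

For (iii), the regular part $f$ solves $\pa_tf=\Delta f-\na\Phi_\mf\cdot\na f+f^2$ away from the atoms, and vanishes at $t=0$. By (i) the atoms lie in $\{|x|^2\le C|t|\}$. At each time their complement is connected. The strong maximum principle gives $f=0$, and (ii) gives the masses. These flows form a compact family, and (ii) prevents two atoms from merging in a limit.
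\end{proof}

\section{Dynamics near a configuration of bubbles, proofs of Proposition \ref{pr:all} and Theorem \ref{th:exist}}\label{sec:dyn}

Given $T$ and $x^i$, we set $s=T-t=e^{-\tau}$ and $w(z,\tau)=s\,u(x^i+\sqrt s\,z,t)$. Then
\begin{equation}\label{eq:w}
\pa_\tau w=\na\cdot(\na w-w\na\Phi_w-\beta zw)
\end{equation}
with $\beta=\frac12$, while \eqref{KS} is the case $\beta=0$. Fix a compact set $\mathcal Z$ of configurations of distinct points. We take it to contain in its interior those of Lemma \ref{le:atoms}(iii) and of the pattern under study. Fix $\delta\le\frac14$ such that the points of each configuration are $10\delta$ apart.

\subsection{Moment identities for one bubble}

Let $w$ solve \eqref{eq:w} on an interval $J$, with $\beta\in\{0,\frac12\}$. Let $z_*(\tau)$ be a bounded $C^1$ curve, and set $y=z-z_*$, $r=|y|$ and $v=\chi_\delta(y)w$. We assume that, for a small number $n$,
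\begin{equation}\label{hyp1}
\int vy=0,\qquad\Big|\int v-8\pi\Big|+\int_{r<4\delta}wr^2\lesssim n,\qquad\|w\|_{C^3(\delta/2<r<4\delta)}\lesssim1 .
\end{equation}
In the moving frame, $v$ feels the external field $V=\beta z+\na\Phi_{w-v}-\dot z_*$. We have $|DV|+|D^2V|\lesssim1$ on $B_{2\delta}$ and $\na\cdot V=2\beta$ on $B_\delta$. Differentiating $\int vy=0$ gives $\int vV=O(n+n|V(0)|)$, so $V(0)=O(n)$. By the weak formulation, $DV(0)$ is uniformly Lipschitz in $\tau$. Put
$$\Ls=\Delta+\Big(V-V(0)-\frac{4y}{r^2}\Big)\cdot\na,\qquad\mathcal R(\varphi)=-\frac12\iint\big(K_\varphi(y,y')-K_\varphi(y,0)-K_\varphi(0,y')\big)vv .$$
For $\varphi$ supported in $B_\delta$ with $|\na\varphi|\lesssim r^2$, the weak formulation reads
\begin{equation}\label{id1}
\frac d{d\tau}\int v\varphi=\int v(\pa_\tau+\Ls)\varphi+\mathcal R(\varphi)+O(n^{3/2}).
\end{equation}
Let $\Lambda(r)$ be one of $1$, $r$, $1+|\ln(r/\sqrt n)|$. Separating the cases $|y'|\le|y|/2$ and $|y'|\sim|y|$ yields
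\begin{equation}\label{bdR}
|\na\varphi|+r|D^2\varphi|\le r^3\Lambda\quad\Longrightarrow\quad|\mathcal R(\varphi)|\lesssim\int vr\int vr\Lambda .
\end{equation}
Moreover,
\begin{equation}\label{K4}
K_{r^4}=\frac2\pi\Big(|y|^2+|y'|^2+y\cdot y'-\frac{2(y\wedge y')^2}{|y-y'|^2}\Big),\qquad S:=\mathcal R(r^4)=\frac2\pi\iint\frac{(y\wedge y')^2}{|y-y'|^2}vv\ge0 .
\end{equation}
Thus $\mathcal R(\varphi)=cS+O(n^{3/2})$ if $\varphi$ has the Taylor expansion $c'+cr^4+O(r^5)$ at the origin.

We have $\Ls r^4=O(r^4)$ and $\Ls r^6=12r^4+O(r^6)$. So there are $C_0$ and $\delta_1\le\delta/2$ such that $\kappa_\pm=r^4\pm C_0r^6$ are increasing and satisfy $\pm\Ls\kappa_\pm\ge r^4$ on $B_{\delta_1}$. For $\e\le\delta_1$ define
$$\zeta_\e=\big(1-\kappa_-(r)/\kappa_-(\e)\big)^3\mathbf 1_{r<\e},\qquad\text{so that}\qquad r^4\mathbf 1_{r<\e/2}\lesssim\Ls\zeta_\e\le C_\e r^4 .$$

\begin{lemma}\label{le:one}
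The following hold uniformly as $n\to0$, for $|J|\lesssim1$ and fixed $\e\le\delta_1$.
\begin{itemize}
\item[(i)] $\int_J(\int vr)^2=o(n)$ and $|\ln n|\int_JS=8\int_J\int vr^2+O(\sup_J\int vr^3)+o(n)$.
\item[(ii)] If $P$ is a harmonic quadratic form and $|\vartheta|+|\dot\vartheta|\le1$, then, with a constant independent of $\e$,
$$\Big|\int_J\vartheta\int v\chi_\e P\Big|\lesssim\sup_J\int_{r<2\e}vr^4+\int_J\int_{\e<r<2\e}vr^2+o(n).$$
\item[(iii)] For a sequence satisfying \eqref{hyp1} locally uniformly on intervals that exhaust $\R$, we have $\int v\zeta_\e\ge8\pi-o(n)$ at each time.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $\varphi=\chi_{\delta/2}r^4\ln r$ in \eqref{id1}, so that $\Ls\varphi=4r^2+O(r^3)$. Write $\ln r=\frac12\ln n+\ln(r/\sqrt n)$. Since $r(1+|\ln(r/\sqrt n)|)\lesssim\sqrt n+r^2/\sqrt n$, \eqref{bdR} gives
$$\mathcal R(\varphi)=-\tfrac12|\ln n|\,S+O\Big(\sqrt n\int vr\Big)+o(n).$$
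So the second claim follows from the first, and in any case $\int_JS\lesssim n/|\ln n|$. Along a subsequence, $S/n\to0$ at almost every time. At such a time, rescale $v$ by the length $\sqrt n$. The second moment stays bounded, so any limit is a centred measure of mass $8\pi$. By Lemma \ref{le:atoms}(ii) it is either $8\pi\delta_0$ or a continuous function. Fatou's lemma in \eqref{K4} excludes the latter. Hence $\int vr=o(\sqrt n)$, and dominated convergence concludes.

(ii) Take $\varphi=\vartheta\chi_\e r^2P$ in \eqref{id1}. Use $\Ls(r^2P)=-4P+O(r^4)$, \eqref{bdR} and (i).

(iii) By \eqref{id1} and (i), $n^{-1}(\int v\zeta_\e-8\pi)$ subconverges locally uniformly to a nondecreasing function $m$. Let $I^0(\tau)d\tau$ be the part carried by $\{y=0\}$ of a weak limit of $n^{-1}vr^2dy\,d\tau$. For $\rho\ll\e$, test the equation with $\varphi=(r^2-r^4/\rho^2)_+$. The singular part of $\Delta\varphi$ is nonnegative, and the field of $v\mathbf 1_{r>\rho}$ is $O(n)$ by Lemma \ref{le:eps}. With \eqref{K4} we find
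$$\frac d{d\tau}\int v\varphi\ge-4\Big(\int_{r<\rho}v-8\pi\Big)+\int vV\cdot\na\varphi-C_\rho\Big(\int vr\Big)^2-C_\rho n^{3/2}.$$
Here $\int_{r<\rho}v\le\int v\zeta_\e+C_\e\rho^2n$. Divide by $n$, then let $n\to0$ and $\rho\to0$. By (ii) the traceless part of $DV(0)$ does not contribute, so $\dot I^0\ge-4m+2\beta I^0\ge-4m$ in distributions. If $m$ were negative at some time, $I^0$ would be negative in the distant past. Thus $m\ge0$.
\end{proof}

\subsection{Analysis in the parabolic zone}

Consider parameters $T,x^1,\dots,x^K$. Near each $x^i$ we follow a \emph{cluster} of bubbles with centres $z(\tau)=(z_j(\tau))\in\mathcal Z$. The centres are defined by $\int w_jy=0$, where $y=z-z_j$ and $w_j=\chi_\delta(y)w$. With $w_0=w-\sum_jw_j$, we set
$$\mu_j=\int w_j-8\pi,\qquad\mu=\sum_j\mu_j,\qquad I_j=\int w_jr^2,\qquad\alpha_j=I_j-4\mu_j,$$
$$A_p=\int w_0\jp z^{-p},\qquad D=A_p+\sum_j\int w_jr^4,\qquad n=A_p+\sum_j(I_j+|\mu_j|).$$
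Sums run over one cluster, and all statements are meant for each cluster. We take $p=1$, except in one step below. While $n$ is small, the implicit function theorem determines the centres as smooth functions of $w$.

We say that $u$ is \emph{$\eta$-concentrated} on $[\tau_0,\tau_1)$ if $n\le\eta$ there, and if at time $\tau_0$ the $C^4$ norm of $w$ is at most $\eta$ at distance $\eta$ or more from all the centres of all clusters. Then $w$ is $o(1)$ in $C^3$ as $\eta\to0$, at any fixed distance from the centres and on the whole interval. For bounded $z$ this is Lemma \ref{le:eps}. If $x$ is at distance $\rho\ge R\sqrt s$ from the nearest $x^i$, put $s'=\min(\rho^2/R^2,e^{-\tau_0})$. By \eqref{weak}, the ball $B(x,R\sqrt{s'}/4)$ has mass $O(R^2\eta+R^{-2})$ whenever $T-t\le2s'$, and Lemma \ref{le:eps} applies again.

Hence \eqref{hyp1} holds for each bubble. On $\Omega_R(\tau)=B_R\setminus\bigcup_jB(z_j,1/R)$, with $R$ large and $\eta$ small, we also have Harnack's inequality
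\begin{equation}\label{harnack}
\sup_{\Omega_R(\tau)}w(\tau)\le C_R\inf_{\Omega_R(\tau')}w(\tau'),\qquad1\le\tau'-\tau\le2 .
\end{equation}
The weak formulation and $V_j(0)=O(n)$ give, for any fixed $p\ge1$,
\begin{equation}\label{ode}
|\dot n|\lesssim n,\qquad|\dot\mu_j|\lesssim D,\qquad\dot z=\na E(z)+O(n+A_1),
\end{equation}
and $\dot\alpha_j=\alpha_j+\int w_j\,y\cdot(2DV_j(0)-\mathrm{Id})y+O(\sqrt{nD}+n^2)$. The matrix here is traceless, so by Lemma \ref{le:one}(ii),
\begin{equation}\label{alpha}
\alpha_j(\tau+h)=e^h\alpha_j(\tau)+O\big(\sup\nolimits_{[\tau,\tau+h]}\sqrt{nD}\big)+o(n),\qquad0\le h\le2 .
\end{equation}

Let $\omega$ be radial, with $\omega(0)=1$, $\omega(\infty)=0$ and $\omega'=-c(|z|-R)_+^3|z|^{-p-4}$, for $R$ large. Let $m$ be $\int w\omega$ minus $8\pi$ times the number of bubbles in the cluster, and let $m_j=\int w_j\zeta_{\delta_1}-8\pi$. Then
$$m=\mu+O(D),\qquad m_j=\mu_j+O(D),\qquad\tilde D:=m-\sum_jm_j\sim D.$$
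Since $|K_\omega(z,z')|\lesssim\jp z^{-1}\jp{z'}^{-p}$ for $|z'|\le|z|$, we get
\begin{equation}\label{masses}
\dot m=-\Dc_0+O(A_1A_p),\qquad\dot m_j=\Dc_j-cS_j+O(n^{3/2}),
\end{equation}
where $\Dc_0=-\int w\big(\Delta\omega+(\frac z2+\na\Phi_{w-w_0})\cdot\na\omega\big)$ and $\Dc_j=\int w_j\Ls_j\zeta_{\delta_1}$. They satisfy
\begin{equation}\label{diss}
\int_{|z|>2R}w|z|^{-p}\lesssim\Dc_0\lesssim D,\qquad\int_{r<\delta_1/2}w_jr^4\lesssim\Dc_j\lesssim D .
\end{equation}

\begin{proposition}[Reduced dynamics]\label{pr:red}
There are $c,c_*,\e_0>0$, with $c_*\le4\pi/M$, such that the following holds as $\eta\to0$. Let $u$ be $\eta$-concentrated on $[\tau_0,\tau_1)$, with $D\le\eta n$ at $\tau_0$.
\begin{itemize}
\item[(i)] $D=o(n)$ on $[\tau_0,\tau_1)$. If $\tau_1=\infty$, then also $\alpha=o(n)$.
\item[(ii)] If $|\alpha|\le\e_0n$ on $[\tau_0,\tau_1)$, then $\mu\sim n$ and, for $0\le h\le3$,
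\begin{equation}\label{decay}
n(\tau)\lesssim\exp\Big(-\sqrt{\ln^2n(\tau_0)+c(\tau-\tau_0)}\Big),\qquad\frac\alpha\mu(\tau+h)=e^h\frac\alpha\mu(\tau)+o(1).
\end{equation}
\item[(iii)] If in addition all $\mu_j\ge c_*\mu$ at $\tau_0$, then all $\mu_j\ge c_*\mu/2$ on $[\tau_0,\tau_1)$. If $\tau_1<\infty$, the solution does not blow up at $\tau_1$.
\end{itemize}
\end{proposition}

\begin{proof}
\step1{The stable part} By \eqref{harnack} and \eqref{diss}, $D(\tau)\lesssim\sum_{j\ge0}\Dc_j(\tau)+\Dc_0(\tau+1)$. By \eqref{masses} and Lemma \ref{le:one}(i), $\tilde D$ increases by at most $Cn/|\ln n|$ on an interval of length at most $2$, and
\begin{equation}\label{contr}
\tilde D(\tau+2)\le(1-c)\tilde D(\tau)+Cn/|\ln n| .
\end{equation}
As long as $D\le\e n$, the quantity $\tilde n=\sum(|\mu_j|+|\alpha_j|)\sim n$ satisfies $\tilde n(\tau+2)\ge(1-C\sqrt\e-o(1))\tilde n(\tau)$, by \eqref{ode} and \eqref{alpha}. Hence $\tilde D/\tilde n$ remains $o(1)$. Suppose next that $|\alpha|\ge\e\sum|\mu_j|$ at some time, with $\e$ fixed. One unit of time later the same inequality holds and $|\alpha|$ has doubled. This cannot go on forever, which proves (i).

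\step2{Exchange of mass} Assume $|\alpha|\le\e_0n$. Then $\mu\sim n$ because $I_j\ge0$, and the second part of \eqref{decay} follows from \eqref{ode} and \eqref{alpha}. Given $\tau'\geq\tau_0+1$, choose a bubble with $I_k\gtrsim\mu$, and apply \eqref{id1} to it on $[\tau'-1,\tau']$ with
$$\varphi=\chi_{\delta_1}\kappa_+\,q_+^4,\qquad q=r^2+\tau'-\tau-\delta_1^2 .$$
We have $(\pa_\tau+\Ls)q=-5+O(r^2)$ and $2\na\kappa_+\cdot\na q\ge16\kappa_+$. So $(\pa_\tau+\Ls)\varphi\ge0$ on $B_{\delta_1}$ if $\delta_1$ was chosen small. Also $\varphi(\tau')=0$ on this ball. The terms outside it are bounded using \eqref{harnack}. With Lemma \ref{le:one}(i) we get, for every $j\ge0$,
$$\Dc_j(\tau'+1)\gtrsim\int_{\tau'-1}^{\tau'-1/2}S_k-Cn^{3/2}\gtrsim\frac\mu{|\ln\mu|}.$$
Thus for $\tau\ge\tau_0+2$ and $\e_0$ small, \eqref{masses} and Lemma \ref{le:one}(i) give
\begin{equation}\label{exch}
m(\tau+1)-m(\tau)\le-\frac{c\,m}{|\ln m|},\qquad m_j(\tau+1)-m_j(\tau)\ge\frac{c\,m-C(m_j)_+}{|\ln m|}.
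\end{equation}
The first inequality proves \eqref{decay}. Take $c_*\le c/(4C)$. Then $m_j/m$ increases over a unit step whenever it lies in $(0,2c_*]$, and it varies by $o(1)$ in unit time. This gives the lower bound in (iii).

\step3{No early blowup} Taking $\e_0\ll c_*$, we have $I_j\gtrsim n$. A blowup at $\tau_1$ would create in some $w_j$ an atom $y_0$ of mass at least $8\pi$, leaving a mass at most $\mu_j$ elsewhere. Then $|y_0|^4\lesssim D$, and Cauchy-Schwarz gives $I_j\le\int w_j|y-y_0|^2\lesssim\sqrt{\mu_jD}=o(n)$. This is a contradiction.
\end{proof}

We write $\sigma=\tau-\tau_0+R_0$ with $R_0$ large. By \eqref{decay}, the error in the equation \eqref{ode} for $z$ is at most $\sigma^{-4}$ once $n(\tau_0)$ is small.

\begin{lemma}\label{le:loj}
If $z\in\mathcal Z$ and $|\dot z-\na E(z)|\le\sigma^{-2}$ on $[\tau_0,\tau_1)$, then $E(z)-\sigma^{-3}$ increases. Given $E_*\in\R$ there is $\theta<1$ such that, if also $|E(z)-E_*|\le\e$ with $\e$ small, then $\int|\na E(z)|d\tau\lesssim(\e+R_0^{-3})^{1-\theta}$.
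\end{lemma}

\begin{proof}
The function $H=E(z)-E_*-\sigma^{-3}$ satisfies $\dot H\gtrsim(|\na E|+\sigma^{-2})^2$. The \L ojasiewicz inequality gives $|H|^\theta\lesssim|\na E|+\sigma^{-2}$ for some $\theta\in[\frac23,1)$. Integrate $|\na E|\lesssim|H|^{-\theta}\dot H$.
\end{proof}

\subsection{Analysis in the inner zone}

We say that $u$ is \emph{$\eta$-trapped} near $\Zb$ on $[\tau_0,\tau_1)$ if it is $\eta$-concentrated and
$$|z-Z|\le\eta,\qquad D+|\alpha|\le\eta\mu,\qquad\mu_j\ge c_*\mu/2 .$$

\begin{proposition}\label{pr:inner}
Trapped solutions have scales $\nu_j(\tau)$ for which the following hold as $\eta\to0$, uniformly for $\tau_0+1\le\tau\le\tau_1-1$.
\begin{itemize}
\item[(i)] $\nu_j^2w_j(\nu_j\,\cdot)\to U$ in $C^\infty_{\rm loc}$, $w_j\lesssim(r+\nu_j)^{-2}$, and $|\ln\nu_j|\sim|\ln\mu|$.
\item[(ii)] Let $\nu_j\ll\rho\le\delta$ and $\iota=\int\chi_\rho wr^2$. Then $\iota=o(\rho^2)$, $\rho^{4+l}|D^lw|=o(\iota)$ for $r\sim\rho$ with $r\le4\delta$, and
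$$\int\chi_\rho w=8\pi+\frac\iota4+o\Big(\frac\iota{\rho^2}\Big),\qquad\int\chi_\rho wy=o\Big(\frac\iota\rho\Big),\qquad\int\chi_\rho w\,y\otimes y=\frac\iota2\mathrm{Id}+o(\iota).$$
\end{itemize}
\end{proposition}

\begin{proof}
We argue along sequences with $\eta\to0$. Let $g$ be smooth, radial and nondecreasing, equal to $r^2$ on $B_1$ and constant outside $B_2$. Set $\Theta(\rho,\tau)=\int w_j\,g(y/\rho)$ for $\rho\le2\delta$. Then $n\lesssim I_j\lesssim\Theta$. In the weak formulation for $\Theta$, the terms coming from $B_\rho$ add up to $O(\rho^{-2}|\int_{B_\rho}w_j-8\pi|)$. Hence
\begin{equation}\label{gron}
|\pa_\tau\Theta|\lesssim\rho^{-2}\Theta .
\end{equation}

\step1{The neck} We claim that, at times at distance at least $\frac12$ from $\tau_0$ and $\tau_1$,
\begin{equation}\label{neck}
\Theta(\rho,\tau)\to0\quad\Longrightarrow\quad\int_{r>\e\rho}w_j=o(\Theta(\rho,\tau))\ \text{ for every }\e>0 .
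\end{equation}
If $\rho\gtrsim1$, this follows from $D=o(I_j)$. If $\rho\to0$, the same bound gives $n=o(\Theta)$. Rescale $u$ parabolically by the length $\rho\sqrt s$ and recentre at the local centre of mass, which is a shift of size $O(\sqrt\Theta)$. By \eqref{gron}, Lemma \ref{le:one}(iii) applies with $\beta=0$ and with $\Theta$ in place of $n$. It gives $\int_{r<\e\rho}w_j\ge8\pi-o(\Theta)$. As $\int w_j=8\pi+o(\Theta)$, \eqref{neck} follows.

Thus $\Theta(2\rho)/\Theta(\rho)\to\frac14$ when $\Theta(\rho)\to0$. Define $\nu_j$ by $\Theta(\nu_j)=\theta_0$, where $\theta_0$ is a small fixed constant. Then $(\nu_j/\rho)^{3}\lesssim\Theta(\rho)\lesssim(\nu_j/\rho)^{3/2}$ for $\rho\ge\nu_j$, whence $|\ln\nu_j|\sim|\ln\mu|$. By \eqref{gron} and Lemma \ref{le:eps}, $|D^lw_j|\lesssim\nu_j^{3/2}r^{-7/2-l}$ for $r\ge C\nu_j$.

\step2{The profile} Let $\mathcal K$ be the set of all limits of $\nu_j^2w_j(\nu_j\cdot)$, at times at distance at least $1-o(1)$ from the endpoints. Its elements are centred, have mass $8\pi$ and satisfy $\int gv=\theta_0$. By Lemma \ref{le:atoms}(ii) they have no atoms. So $\mathcal K$ is compact in $C^\infty_{\rm loc}$, with $|D^lv|\lesssim\jp y^{-7/2-l}$.

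The limit flow through $v\in\mathcal K$ never has an atom, since it would then be a constant Dirac mass by Lemma \ref{le:atoms}. Its time slices therefore belong to $\mathcal K$ up to translation and scaling. At mass $8\pi$, the free energy $\int v\ln v-\frac12\int v\,G*v$ is invariant under these symmetries. It is continuous on $\mathcal K$, and is dissipated at the rate $\int v|\na(\ln v-\Phi_v)|^2$. Its maximisers and minimisers on $\mathcal K$ thus solve $-\Delta\ln v=v$. By \cite{CL}, the finite mass solutions of this equation are the translates and dilates of $U$. Hence the free energy is constant on $\mathcal K$, all its elements are stationary, and $\mathcal K$ is a single dilate of $U$. Multiplying $\nu_j$ by a constant proves (i).

\step3{Moments} By \eqref{neck}, $\iota=(1+o(1))\rho^2\Theta(\rho)$. The pointwise bounds follow from Lemma \ref{le:eps}. The mass equals $8\pi+\mu_j+o(\Theta)$. If $\rho\to0$, both $\mu_j$ and $\iota$ are $o(\Theta)$; otherwise $\iota=4\mu_j+o(n)$. The first moment is at most $\int_{r>\rho}w_jr$, which is $o(\rho\Theta)$ by summing \eqref{neck} over dyadic annuli.

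It remains to treat the traceless second moment. Fix $\e>0$ and put $r_0=\e\sqrt\iota$. Consider the times $\tau'=\tau-\rho^2+h$ with $0<h\le\rho^2$. Since $\int U|y|^2=\infty$, (i) and \eqref{gron} give $\nu_j(\tau')\ll r_0$. So for $r_0\le r\le\rho$ we have $r^{4+l}|D^lw|=o(\iota)$ and $|\na\Phi_{w_j}+4y/r^2|\lesssim\sqrt\iota/r^2$. In polar coordinates, $Y=\iota^{-1}r^4\int_0^{2\pi}we^{2i\theta}d\theta$ then satisfies $Y=o(1)$ and
$$\pa_hY-\pa_r^2Y+\frac3r\pa_rY+\frac4{r^2}Y=o(1)\,\frac1{r^2}\Big(\frac{r_0}r+r\Big).$$
On the region $r_0<r<\sqrt h$, compare its real and imaginary parts with $o(1)\big(\sqrt{r_0/r}+r/\sqrt h\big)$. This gives $\int_{r_0}^\rho|Y|dr/r=o(1)$ at time $\tau$. The ball $B_{r_0}$ contributes $O(\e^2\iota)$ to the moment, and $\e$ is arbitrary.
\end{proof}

\subsection{Proof of Proposition \ref{pr:all}}

Take for $x^i$ the atoms of $u(T)$. By Lemmas \ref{le:eps} and \ref{le:atoms}, $u$ is $\eta$-concentrated on $[\tau_0,\infty)$, with $\eta\to0$ as $\tau_0\to\infty$.

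\step1{Proof that $D=o(n)$} Let $\ell(\tau)$ be the value of $w$ at a fixed point far from the centres. By \eqref{harnack}, $\ell(\tau')\le C_1^{\tau-\tau'}\ell(\tau)$ for large $\tau'\le\tau-1$. For $\varphi=(1-\chi_R)|z|^{-p}$ with $R=R(p)$ large, the computation leading to \eqref{masses} gives, for large $\tau$,
\begin{equation}\label{far}
\frac d{d\tau}\int w\varphi\le-\frac p4\int w\varphi+C_p\,\ell(\tau+1).
\end{equation}
We first take $p>4\ln C_1$. Then $A_p(\tau)\lesssim\ell(\tau+2)$, so $D(\tau)\lesssim\sum_{j\ge1}\Dc_j(\tau)+\Dc_1(\tau+3)$. Given $\tau_k\to\infty$, shift time by $\tau_k$, divide by $n(\tau_k)$, and pass to the limit in \eqref{masses}. By Lemma \ref{le:one}, the limits satisfy $\dot m_j=\Dc_j$ and $m_j\ge0$, and $\tilde D$ is nonincreasing. Therefore the $\Dc_j$ with $j\ge1$ are integrable near $-\infty$, and so is $\tilde D$. This forces $\tilde D=0$. Hence $D=o(n)$ for this $p$, and $\ell=o(n)$.

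By \eqref{ode} and \eqref{alpha}, $\tilde n(\tau+1)\ge(1-o(1))\tilde n(\tau)$. So \eqref{far} with $p=1$ yields $A_1=o(n)$, and we may return to $p=1$.

\step2{Conclusion} Proposition \ref{pr:red}(i) and (ii) now apply. By \eqref{contr}, $D\lesssim\mu/|\ln\mu|$ for large $\tau$. With \eqref{masses} and \eqref{exch} this gives $|\ln\mu|\sim\sqrt\tau$. Since $m_j\ge-o(m)$, the ratio $m_j/m$ gains at least $c/\sqrt\tau$ per unit step while it is below $2c_*$. Thus $\mu_j\ge\frac32c_*\mu>0$ eventually, and $M>8\pi N$. By Lemma \ref{le:loj}, $E(z)$ converges, and then $z$ converges to an equilibrium. So for every $\eta$, the solution is $\eta$-trapped after some time. Proposition \ref{pr:inner}(i) concludes, with $x_j=x^i+\sqrt s\,z_j$ and $\lambda_j=\sqrt s\,\nu_j$. \qed

\subsection{Proof of Theorem \ref{th:exist}}

Let $\Pi_+,\Pi_0,\Pi_-$ be the projections on the positive, null and negative spaces of $D^2E(Z)$, taken cluster by cluster. Let $f\ge0$ have mass $M-8\pi N$, and be either a multiple of $\jp x^{-5}$ or in $C_c^\infty$. Let $\varrho\in C_c^\infty$ be a radial probability density, and $\varrho_l=l^{-2}\varrho(\cdot/l)$. We choose, in this order, $\e_1\ll\e_0$, $R_0$ large, $\mu_0$ small and $T=e^{-\tau_0}$ small. Consider
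$$u_0=cf+(8\pi+\mu_0)\sum_{i,j}\varrho_{l_j\sqrt T}\big(x-x^i-\sqrt T\,\xi_j\big),\qquad l_j^2\sim\mu_0,\qquad\Pi_-(\xi-Z)=0,$$
where $c$ is chosen so that the mass is $M$. At $\tau_0$ we have $\mu_j=\mu_0+O(T)$ and $D\lesssim\mu_0^2+\sqrt T$, so Proposition \ref{pr:red} applies. Extend $\alpha/\mu$ to $\tau<\tau_0$ as a multiple of $e^\tau$, and set
$$q_1=\frac1{\e_1}\int_0^1e^h\frac\alpha\mu(\tau-h)\,dh,\qquad q_2=\sigma^2(\Pi_++\Pi_0)(z-Z),\qquad\|q\|=\max(|q_1|,|q_2|).$$
We can parametrise $(l_j^2,\xi_j)$ affinely by $q^0$ in the ball $\|q^0\|\le\frac32$, in such a way that $q(\tau_0)=q^0+o(1)$.

As long as $\|q\|\le2$, Proposition \ref{pr:red} and a continuity argument show that the solution exists and stays concentrated. Moreover $\alpha/\mu=\e_1q_1+o(1)$, $|\dot z-\na E(z)|\le\sigma^{-4}$ and $|\Pi_-(z-Z)|\lesssim\sigma^{-4}$. Hence
$$\dot q_1=q_1+o(1),\qquad\frac12\frac d{d\tau}|q_2|^2\ge\frac2\sigma|q_2|^2-\frac C{\sigma^2}.$$
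So $\|q\|$ is strictly increasing whenever it lies in $[1,2]$. Suppose that every solution reaches $\|q\|=2$. The exit point is then a continuous map from the ball to the sphere $\|q\|=2$. Its restriction to the boundary is homotopic to the identity away from the origin, which is impossible. Therefore some solution has $\|q\|<2$ for all $\tau$. It satisfies $n\to0$ and $z\to Z$, and it stays bounded away from the $x^i$. \qed

\section{The adjoint linearised flow}\label{sec:adj}

If $h$ solves the linearisation of \eqref{KS} at $u$, then $\frac d{dt}\int h\phi=\int h\,\As\phi$, where
$$\As\phi=\pa_t\phi+\Delta\phi-\int K_\phi(\cdot,x')u(x')dx'=\pa_t\phi+\Delta\phi+\na\Phi_u\cdot\na\phi-\na G*(u\na\phi).$$
Since our perturbations have zero mass, we work modulo functions of $t$. Then $a\cdot x+\frac b2|x|^2$ solves $\As\phi=0$ for every $u$. We call these solutions \emph{trivial}. The equation $\As\phi=-F$ is solved backward in time, and we use two general facts about it.

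The first is \emph{interior regularity}. Suppose that $\na\phi$, and all space derivatives of $u$ and $\na F$, are bounded on $B_2\times[0,4]$, and that $\int u|\na\phi|\jp x^{-2}$ is bounded. Then all space derivatives of $\na\phi$ and $\pa_t\na\phi$ are bounded on $B_1\times[0,1]$. Indeed, the far part of $\na G*(u\na\phi)$ is harmonic with bounded gradient, and the near part gains a derivative. One can therefore bootstrap with estimates for the heat equation.

The second is an identity. For $\xi=\na\phi$ and a vector field $X(x)$,
\begin{equation}\label{idX}
\frac d{dt}\int uX\cdot\xi=\mathcal B(X,\phi)-\int uX\cdot\na F,
\end{equation}
$$\mathcal B=\int u\big[(\Delta X+\na\Phi_u\cdot\na X)\cdot\xi+2\na X:\na\xi\big]-\frac12\iint D^2G(x-x')\big(\xi(x)-\xi(x'),X(x)-X(x')\big)uu .$$

\subsection{Regularity uniform in the scales}

Let $u$ be $\eta$-trapped near $\Zb$ on $[\tau_0,\tau_1)$, with $\tau_1\le\infty$. The index $j$ now runs over all $N$ bubbles, with centres $x_j(t)$ and scales $\lambda_j(t)$. We consider, for $\tau\ge\tau_0+1$, solutions of
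\begin{equation}\label{adj}
\As\phi=-F,\qquad F=\frac1s\sum_j\chi_\delta(y_j)\Big(p_j+q_j\cdot y_j+\frac{f_j}2|y_j|^2\Big),\qquad y_j=\frac{x-x_j}{\sqrt s},
\end{equation}
whose coefficients depend on $\tau$. If $\tau_1<\infty$, we require $\phi=F=0$ for $\tau\ge\tau_1-2$. Fix $\gamma>0$ such that $2\gamma$ is less than all positive eigenvalues of $D^2E(Z)$; in particular $\gamma<\frac14$. Define
$$\|\phi\|_\tau=\sup_x\big(1+\min_j|y_j|\big)^{1-\gamma}\sqrt s\,|\na\phi|,\qquad\sN(\tau)=\sup_{\tau'\ge\tau}e^{\gamma\tau'}\|\phi\|_{\tau'},\qquad\sF=\sup_\tau e^{\gamma\tau}|(p,q,f)| .$$
Let $\operatorname{osc}_j(t,\rho)$ be the distance in $L^\infty(B(x_j(t),\rho)\times[t,t+\rho^2])$ from $\na\phi$ to the gradients of trivial solutions. Set
$$\sH(\tau)=\sN(\tau)+\sF+\sup\Big\{s^{\frac54-\gamma}\rho^{-\frac32}\operatorname{osc}_j(t,\rho):\ 1\le j\le N,\ s\le e^{-\tau},\ \lambda_j(t)\le\rho\le\sqrt{s/2}\Big\}.$$
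We call $\phi$ \emph{admissible} if $\sH(\tau_0+1)<\infty$. This is automatic for solutions vanishing for large $\tau$, because then $\na\phi$ is smooth in $x$ and $O(\jp x^{-1})$.

\begin{proposition}\label{pr:sch}
If $\eta$ is small, admissible solutions satisfy $\sH(\tau)\lesssim\sN(\tau)+\sF$.
\end{proposition}

We first record what $\sH$ controls. Put $H=\sH s^{\gamma-5/4}$, $a_j=\na\phi(x_j)$, $b_j=\frac12\Delta\phi(x_j)$ and $d_j=|x-x_j|+\lambda_j$. The best trivial gradients at radii $\rho$ and $2\rho$ differ by $O(H\rho^{3/2})$ on $B(x_j,\rho)$. At radius $\sqrt{s/2}$ they are controlled by $\sN$. After subtracting the one that is best at radius $\rho$, we thus have
\begin{equation}\label{growth}
|\na\phi(x,t')|\lesssim H\big(\rho+|x-x_j(t)|+\sqrt{t'-t}\big)^{3/2},\qquad x\in\R^2,\quad t\le t'\le t+s/2 .
\end{equation}
By Proposition \ref{pr:inner}(i), \eqref{weak} and Lemma \ref{le:eps}, interior regularity applies on cylinders of size $c\min_j(d_j,\sqrt s)$. For the original $\phi$ this gives $|D^2\phi|\lesssim Hs^{1/4}$ everywhere, and
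\begin{equation}\label{hess}
\begin{gathered}
|D^2\phi-b_j\mathrm{Id}|+d_j|D^3\phi|\lesssim Hd_j^{1/2}\qquad\text{for }d_j\le\delta\sqrt s,\\
|b_j(t')-b_j(t)|\lesssim H\big(t'-t+\lambda_j^2(t)+\lambda_j^2(t')\big)^{1/4}\qquad\text{for }t\le t'\le t+s/2.
\end{gathered}
\end{equation}

At scales much larger than $\lambda_j$ the bubble is a Dirac mass, and the limit equation for $\phi$ does not determine $a_j$ and $b_j$. The next lemma recovers their laws from the symmetries of \eqref{KS}.

\begin{lemma}[Modulation laws]\label{le:mod}
Consider a sequence with $\eta\to0$, rescaled parabolically around $(x_j(t),t)$ by a length $\rho$ with $\lambda_j\ll\rho\le\delta\sqrt s/8$. In the new variables, suppose that on a short time interval
$$|\na\phi|+|\na F|\lesssim\jp x^{3/2},\qquad|D^2\phi|\lesssim\jp x^{1/2},\qquad|D^2\phi-b_j\mathrm{Id}|\lesssim d_j^{1/2}\ \text{ on }B_4.$$
Let $V=\na G*((1-\chi)u)$, $\Psi=\na G*((1-\chi)u\na\phi)$ modulo constants, and $f=\frac12\Delta F(x_j)$. Then, in distributions,
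\begin{equation}\label{mod}
\dot a_j+DV(x_j)a_j-\na\Psi(x_j)+\na F(x_j)\to0,\qquad\frac d{dt}\Big[\frac{s(t)^2}{s(0)^2}\big(\dot b_j+f\big)\Big]\to0 .
\end{equation}
\end{lemma}

\begin{proof}
\step1{Localisation} On a short interval, $x_j$ stays in $B_{1/4}$, and $\lambda_j\to0$ by \eqref{gron}. Let $v=\chi u$, and let $\iota$ be its second moment at time $0$. Then
$$\pa_tv=\na\cdot(\na v-v\na\Phi_v-vV)+k,\qquad\pa_t\phi+\Delta\phi-\int K_\phi v+V\cdot\na\phi=\Psi-F.$$
The error $k$ is supported in $1\le|x|\le2$. By Proposition \ref{pr:inner}(ii), $k$, $\na k$ and $\pa_tk$ are $o(\iota)$. We normalise $\phi$ and $F$ to vanish at a fixed point of this annulus. Then $\phi$, $F$ and $\Psi$ are bounded on $B_3$.

On $B_1$, the functions $V$ and $\Psi$ are harmonic and $\na\cdot V=0$. On $B_3$, all space derivatives of $V$, $\pa_tV$, $\na\Psi$ and $\pa_t\na\Psi$ are bounded. For the mass in $B_5$ this is interior regularity. For the rest it follows from \eqref{weak}, and from \eqref{idX} with fields satisfying $|D^lX|\lesssim\jp x^{-2-l}$, after symmetrising the term containing $\na\Phi_u$.

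Let $\bar x(t)$ be the trajectory of $V$ starting at the centre of mass of $v$. By Proposition \ref{pr:inner}(ii), the centre of mass solves the same equation up to $o(\iota)$, so $|\bar x-x_j|=o(\iota)$. We pass to the frame $y=x-\bar x$, where the equations keep their form and $V(0,t)=0$. Again by Proposition \ref{pr:inner}(ii),
\begin{equation}\label{harm}
\int vP=o(\iota)\quad\text{if }\|P\|_{C^3}\lesssim1\text{ and }P(0)=\Delta P(0)=0,\qquad\int v|y|^2d_j^{1/2}=o(\iota).
\end{equation}
The virial identity shows that $I=\int v|y|^2$ satisfies $\dot I=-I/s+o(\iota)$. Hence $I/\iota-s(t)/s(0)\to0$ in $C^1$. Also $\frac d{dt}\int v$ and $\frac d{dt}\int vy$ are $o(\iota)$.

\step2{Symmetries} Let $L$ be the linearisation of the equation for $v$, with $V$ and $k$ frozen. If $\pa_th=Lh+R$, then $\frac d{dt}\int h\phi=\int R\phi+\int h(\Psi-F)$. Translations and scaling provide the pairs
\begin{align*}
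h&=\pa v,&R&=-\na\cdot(v\,\pa V)+\pa k\qquad(\pa=\pa_1,\pa_2,\pa_t),\\
h&=\na\cdot(yv),&R&=-2\pa_tv-\na\cdot\big(v(V+y\cdot\na V)\big)+4k+y\cdot\na k.
\end{align*}
The space derivatives give the first law in \eqref{mod}. For $B=\int v\,y\cdot\na\phi$ and $A=\int\phi\,\pa_tv$, the other two pairs give
\begin{align*}
\dot B&=2A-\int v(V+y\cdot\na V)\cdot\na\phi+\int v\,y\cdot\na(\Psi-F)+o(\iota),\\
\dot A&=\int v\,\pa_tV\cdot\na\phi+\int(\Psi-F)\pa_tv+o(\iota).
\end{align*}
Insert $\na\phi=\na\phi(0)+b_jy+O(|y|(d_j+o(1))^{1/2})$. By \eqref{harm}, $B=b_jI+o(\iota)$, and the integrals containing $V$ or $\na\Psi$ are $o(\iota)$. With $\Psi^0=\Psi-\Psi(0)$, we have
$$\int\Psi\,\pa_tv=\frac d{dt}\int v\Psi^0-\int v\,\pa_t\Psi^0+o(\iota),$$
and \eqref{harm} applies to both integrals. Finally, $F$ is affine plus $\frac f2|y|^2$ on the support of $v$. Therefore $(b_jI)'=2A-fI$ and $2\dot A=-f\dot I$, up to errors that are $o(\iota)$ in distributions. Since the limit of $I/\iota$ is affine, eliminating $A$ gives the second law.
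\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sch}]
Otherwise there is a sequence with $\eta\to0$ and $\sN+\sF=o(\sH)$. Choose $(j,t,\rho)$ realising half of the supremum in $\sH$. Then $\rho\ll\sqrt s$. Subtract the best trivial solution, rescale the cylinder to $B_1\times[0,1]$, and normalise $H=1$. The gradient of the forcing tends to zero. By \eqref{growth}, \eqref{hess} and interior regularity, the gradients subconverge locally uniformly on $\R^2\times[0,\infty)$. The limit $\na\psi$ is not trivial. We show that this is impossible.

\medskip\noindent\underline{The case $\rho\gg\lambda_j$.} The rescaled solutions tend to $8\pi\delta_0$. In Lemma \ref{le:mod}, $V$ and $\na\Psi$ tend to zero with their derivatives, and $s\to\infty$. So the limit of $a_j$ is constant and that of $b_j$ is affine. The latter is also constant, by \eqref{hess}. After subtracting a trivial solution, we obtain
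$$\pa_t\psi+\Delta\psi-\frac4r\pa_r\psi=0,\qquad|\na\psi|+r|D^2\psi|\le Cr^{3/2}\qquad\text{for all }t\ge0 .$$
Then $\pa_t\psi=O(r^{1/2})$, so we may assume $|\psi|\le Cr^{5/2}$. The subsolution $\pm\psi-\e(r^2+r^3)$ is negative outside a fixed annulus, and bounded on it for all $t\ge0$. By exponential decay for the Dirichlet problem on the annulus, it is nonpositive. Thus $\psi=0$.

\medskip\noindent\underline{The case $\rho\sim\lambda_j$.} After a fixed dilation, the rescaled solutions tend to $U$. Put $h=\na\cdot(U\na\psi)$ and $\Ms h=h/U-G*h$. The limit equation is $\pa_t\na\psi=-\na\Ms h$. We use \cite[Lemma 2.1 and Proposition 2.3]{RS}, as recalled in \cite{CGMN1}. On functions of zero mass in $L^2(U^{-1})$, the form $Q=\int h\Ms h$ is nonnegative, with kernel spanned by $\pa_1U$, $\pa_2U$ and $\na\cdot(xU)$.

At each time, subtracting a trivial solution changes neither $Q$ nor $\na\Ms h$. After this subtraction, \eqref{hess} gives $|h|\lesssim\jp x^{-7/2}$ and $|\na\Ms h|\lesssim\jp x^{-1/2}$, uniformly in $t$. So $Q$ is bounded, and $\dot Q=2\int U|\na\Ms h|^2$. Along some times $t_k\to\infty$, therefore, $\Ms h-\Ms h(0)\to0$ locally uniformly. By dominated convergence $Q(t_k)\to0$. As $Q$ is nonnegative and nondecreasing, it vanishes.

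Hence $\na\psi$ is independent of time, and $\na\cdot(U\na\psi)=0$ after subtracting a trivial solution. Now $|\psi|\lesssim\jp x^{5/2}$, and $r^3$ is a supersolution of this equation outside a large ball. So $\psi$ attains its maximum in that ball, and is constant.
\end{proof}

\subsection{The limit in the parabolic zone}

We write $\hat a_j=\sqrt s\,a_j$ and $\hat b_j=s\,b_j$. Note that a parabolic rescaling of $u$ shifts $\tau$.

\begin{lemma}\label{le:lim}
Consider admissible solutions with $\eta\to0$ and $\sN(\tau_*)+\sF\lesssim1$, for a fixed $\tau_*\ge\tau_0+1$. Along a subsequence, $(\hat a,\hat b)$ converges locally uniformly on $[\tau_*,\infty)$ to a solution of
\begin{equation}\label{lin}
-\pa_\tau\hat a=D^2E(Z)\hat a+q,\qquad-\pa_\tau\hat b=\hat b+f,\qquad|\hat a|+|\hat b|\lesssim e^{-\gamma\tau},
\end{equation}
where $q$ and $f$ are weak limits. If $\sF\to0$ and this solution is zero, then $\|\phi\|_\tau\to0$ locally uniformly.
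\end{lemma}

\begin{proof}
Compactness follows from Proposition \ref{pr:sch} and \eqref{hess}. Near a cluster, translated to the origin, $u$ tends to $8\pi\sum_j\delta_{x_j}$ with $x_j=\sqrt s\,Z_j$. The first law in \eqref{mod} becomes
$$\dot a_j=-8\pi\sum_{k\ne j}D^2G(x_j-x_k)(a_j-a_k)-s^{-3/2}q_j,$$
which is the equation for $\hat a$. The second gives $\pa_\tau\hat b+\hat b+f=\text{const}$. The constant is zero because $\hat b$ and $f$ decay.

Suppose now that $\sF\to0$ and $\hat a=\hat b=0$. Away from the curves $x_j$, the limit of $\phi$ solves
$$\pa_t\phi+\Delta\phi-4\sum_j\frac{x-x_j}{|x-x_j|^2}\cdot\na\phi=0,\qquad|\na\phi|\lesssim s^{\gamma/2}(\sqrt s+|x|)^{\gamma-1}.$$
By \eqref{hess}, $\na\phi$ and $\pa_t\phi$ vanish on the curves, so $\phi$ is constant on each of them. These constants differ by $O(s^\gamma)$, so they are equal, and we take them to be zero. Then $|\phi|\lesssim s^{\gamma/2}(\sqrt s+|x|)^\gamma$, which vanishes at $s=0$. The maximum principle gives $\phi=0$.

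It remains to consider points $x_k$ whose distance $R_k$ to all the centres tends to infinity. Near $x_k$, the functions $u$ and $\na\Phi_u$ tend to zero locally smoothly, and $R_k^{1-\gamma}\int u|\na\phi|\jp{x-x_k}^{-2}\to0$. So $R_k^{1-\gamma}\na\phi(x_k+\cdot)$ subconverges to a solution of $\pa_t\xi+\Delta\xi=0$ with $|\xi|\lesssim s^{\gamma/2}$. Such a solution is zero.
\end{proof}

\begin{corollary}\label{co:three}
There is $L$ such that, if $\eta$ is small, admissible solutions satisfy
$$\sN(\tau+L)\le\tfrac12\sN(\tau)+L\sF\qquad\text{for all }\tau\ge\tau_0+1.$$
\end{corollary}

\begin{proof}
Otherwise, after shifting and normalising, there are solutions with $\eta\to0$, $\sF\to0$, $\|\phi\|_0\ge\frac12$ and $\sN(-L)\le1$, where $L\to\infty$. The limit $(\hat a,\hat b)$ solves the homogeneous system \eqref{lin} on $\R$ and is $O(e^{-\gamma\tau})$. It is zero, since $\gamma$ is not an eigenvalue. This contradicts Lemma \ref{le:lim}.
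\end{proof}

\section{Construction of the manifolds, proof of Theorem \ref{th:main}}\label{sec:man}

The set $\Wc_\Zb$ is nonempty by Theorem \ref{th:exist}. We work with points $\ub=(u_0,T,x^1,\dots,x^K)$ of $\Xc_M\times\R^{1+2K}$, whose tangent space we call $\Yc$. Let $\tilde\Wc$ be the set of $\ub$ such that $u_0\in\Wc_\Zb$ has blowup time $T$ and blowup points $x^i$. Fix $\ub^*\in\tilde\Wc$, with solution $u^*$. After rotating and relabelling the $Z^i$, its pattern is exactly $\Zb$. The number of unstable modes is
$$d=N+\operatorname{rank}\Pi_+=N+2K+\sum_i\ind Z^i.$$

\subsection{An isolating neighbourhood}

We choose $\eta$ small, then $\tau_0$ large, then a small neighbourhood $\mathcal O$ of $\ub^*$. Let $\Tc_\tau$ be the open set of $\ub\in\mathcal O$ whose solution, in the self-similar variables defined by $\ub$, exists on $[\tau_0,\tau]$ and satisfies there
$$n<\eta,\qquad|\alpha|<\eta\mu,\qquad|z-Z|<\eta .$$
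For $\tau\geq\tau_0+4$, define on $\Tc_\tau$ the $C^1$ map
$$\Fc_\tau(\ub)=\int_{\tau-3}^{\tau-2}\Big(\frac\alpha\mu,\ \Pi_+(z-Z)\Big)d\tau'\in\R^d,\qquad\text{and let}\qquad\Vc_\tau=\{\ub\in\Tc_\tau:|\Fc_\tau(\ub)|\le\eta^2\}.$$

\begin{lemma}\label{le:iso}
\begin{itemize}
\item[(i)] Points of $\Tc_\tau$ are $\eta$-trapped. A limit in $\mathcal O$ of points of $\bigcup_{\tau'\ge\tau}\Vc_{\tau'}$ belongs to $\Tc_\tau$. In particular, $\Vc_\tau$ is closed in $\mathcal O$.
\item[(ii)] If $u_0\in\Wc_\Zb$ tends to $u_0^*$, then its blowup time and its suitably labelled blowup points tend to those of $u_0^*$.
\item[(iii)] $\tilde\Wc\cap\mathcal O=\bigcap_\tau\Tc_\tau$, and $|\Fc_\tau|<\eta^2$ on this set for all $\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By the proof of Proposition \ref{pr:all}, at time $\tau_0$ we have $\mu_j\ge c_*\mu$ on $\mathcal O$. The other initial quantities in Proposition \ref{pr:red} are as small as we wish compared with $\eta$. By \eqref{decay}, so are $\sup n$, $\int n\,d\tau$, and all the errors $o(1)$ in that proposition. Thus points of $\Tc_\tau$ are $\eta$-trapped.

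For $\ub\in\Vc_\tau$, integrate the equations for $\alpha/\mu$ and $\Pi_+(z-Z)$ from the end of the interval, and the equation for $\Pi_-(z-Z)$ from $\tau_0$. These three quantities are then $O(\eta^2)$ on $[\tau_0,\tau]$. By nondegeneracy, only the rotations remain. Since $z^\perp\cdot\na E(z)=0$, in each cluster
$$\frac d{d\tau}Z^\perp\cdot z=(Z-z)^\perp\cdot\na E(z)+O(n).$$
Lemma \ref{le:loj} gives $|\Pi_0(z-Z)|\lesssim\eta^{1+2(1-\theta)}$. So the inequalities defining $\Tc_\tau$ hold with $\eta/2$ in place of $\eta$. They pass to the limit, and the limit solution exists on the whole interval by Proposition \ref{pr:red}(iii).

(ii) The blowup time converges by Lemma \ref{le:T}. So $u(T)$ converges narrowly to $u^*(T^*)$, by \eqref{weak}. The atoms of $u(T)$ thus approach those of $u^*(T^*)$, and each of the latter attracts at most its own mass. Both measures have $K$ atoms, of total mass $8\pi N$. Hence the atoms correspond one to one, with equal masses.

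(iii) A point of $\bigcap_\tau\Tc_\tau$ blows up at $(T,x^i)$, with equilibria within $\eta$ of the $Z^i$. By nondegeneracy these are rotations of the $Z^i$.

Conversely, let $\ub\in\tilde\Wc$ tend to $\ub^*$. By the proof of (ii), parabolic rescalings of $u$ at $(x^i,T)$, by any lengths tending to zero, subconverge to flows as in Lemma \ref{le:atoms}(iii). So $u$ is $\eta'$-concentrated on $[\tau_0,\infty)$, where $\eta'$ is as small as we wish if $\tau_0$ is large and $\mathcal O$ small. By Proposition \ref{pr:red}, $|\alpha|/\mu\ll\eta^2$ and \eqref{decay} holds. By Lemma \ref{le:loj}, the energy of each cluster is increasing up to a small error, and it starts close to $E(Z^i)$. The final energies add up to $\sum_iE(Z^i)$. Hence each energy stays close to $E(Z^i)$. Lemma \ref{le:loj} then gives $|z-Z|\ll\eta^2$ on $[\tau_0,\infty)$.
\end{proof}

\subsection{The conormal space}

We now write $\sN$ for $\sN(\tau_0+1)$, and we continue adjoint solutions down to $t=0$ without forcing. Let $\Ec$ be the space of admissible solutions of $\As\phi=0$ along $u^*$, with $\tau_1=\infty$.

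Fix a small $t_0>0$, and cutoffs $\chi^i$ with disjoint supports, equal to $1$ near the blowup points of $u^*$. To an admissible $\phi$ we associate the linear form on $\Yc$
$$\Jc\phi\,[h,T',x']=\int h\,\phi(0)+T'\int\phi\,\pa_tu\Big|_{t_0}-\int uX\cdot\na\phi\Big|_{t_0}-\int_{t_0}^T\mathcal B(X,\phi)\,dt,\qquad X=\sum_i\chi^ix'_i .$$
As $\na X$ is supported where $u$ is regular, $|\mathcal B|\lesssim s^{\gamma-1/2}(\sN+\sF)$, which is integrable. Before the time $\tau_0+1$, the solution $u$ is bounded, and Duhamel's formula bounds $\na\phi$ in a H\"older norm. So $\|\Jc\phi\|\lesssim\sN+\sF$. Constants may now depend on $u^*$ and $\tau_0$.

For $c=(c^\alpha,c^z)\in\R^d$, the differential of $c\cdot\Fc_\tau$ with respect to the solution is integration against a forcing $F$ of the form \eqref{adj}. It is supported in $[\tau-3,\tau-2]$, where
\begin{equation}\label{force}
f_j=\frac{2c_j^\alpha}\mu,\qquad q=\frac{c^z}{8\pi}+O(\eta\bar c),\qquad p=O(\bar c),\qquad\bar c=|c^z|+|f| .
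\end{equation}
Let $\phi_{\tau,c}$ be the solution of \eqref{adj} that vanishes at later times. Varying $T$ and the $x^i$ amounts to perturbing $u$ by $T'\pa_tu+X\cdot\na u$, and $\pa_tu$ solves the linearised equation. By duality and \eqref{idX},
\begin{equation}\label{dF}
c\cdot d\Fc_\tau(\ub)=\Jc\phi_{\tau,c}.
\end{equation}

\begin{lemma}\label{le:E}
\begin{itemize}
\item[(i)] Let $\phi_k$ be admissible along $\ub_k\in\Tc_{\tau_k}$, where $\ub_k\to\ub^*$ and $\tau_k\to\infty$, or along $\ub^*$ with $\tau_1=\infty$. If $\sN=1$ and $\sF\to0$, then along a subsequence $\na\phi_k\to\na\phi$ locally uniformly and $\Jc\phi_k\to\Jc\phi$ in $\Yc^*$, with $\phi\in\Ec\setminus\{0\}$.
\item[(ii)] $\Jc$ is injective on $\Ec$, and $\dim\Ec\le d$.
\item[(iii)] Let $\ub\in\Tc_\tau$, $|c|=1$ and $l=c\cdot d\Fc_\tau(\ub)$. As $\ub\to\ub^*$ and $\tau\to\infty$, we have $\|l\|\gtrsim e^{\gamma\tau}$ and $\dist(l,\Jc\Ec)=o(\|l\|)$. In particular $\dim\Ec=d$.
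\item[(iv)] No nonzero vector $(0,T',x')$ is annihilated by $\Jc\Ec$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Proposition \ref{pr:sch} gives convergence to some $\phi\in\Ec$. Dominated convergence gives $\Jc\phi_k\to\Jc\phi$. By Corollary \ref{co:three}, the supremum defining $\sN$ is approached at times $\tau\le\tau_0+1+L$. It is not approached at points tending to infinity, by the last paragraph of the proof of Lemma \ref{le:lim}. Thus $\phi\ne0$.

(ii) Let $\phi\in\Ec$ and $\xi=\na\phi$. Then
$$\pa_t\xi+\Delta\xi+\na\Phi_u\cdot\na\xi=-D^2\Phi_u\,\xi+D^2G*(u\xi).$$
Outside a large ball the coefficients are bounded up to time $T$, the right side is in $L^2_{t,x}$, and $\xi\to0$ uniformly as $t\to T$. After a cutoff, Duhamel's formula gives $\xi(t)\in L^2$ for $t<T$. On compact subintervals of $[0,T)$ we have $D^2\Phi_u\in L^\infty_tL^4_x$, so $\|\pa_t\xi+\Delta\xi\|_{L^2}\lesssim\|\xi\|_{H^1}$. By backward uniqueness for this inequality \cite{LM}, $\xi(0)=0$ implies $\xi=0$. So $\Jc$ is injective.

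Suppose $\dim\Ec>d$. For $\tau_k\to\infty$, choose $\phi_k\in\Ec\setminus\{0\}$ with $\Pi_+\hat a=0$ and $\hat b=0$ at $\tau_k$. Shift $\tau_k$ to $0$ and normalise $\sN(0)=1$. Lemma \ref{le:lim} applies, because $u^*$ is $o(1)$-trapped at late times. The decay in \eqref{lin} forces $\hat a=\Pi_+\hat a$ in the limit, so the limit is zero. Hence $\|\phi_k\|_\tau\to0$ on $[0,L]$. But $\sN(L)\le\frac12$ by Corollary \ref{co:three}, a contradiction.

(iii) Take $\phi=\phi_{\tau,c}$, so that $\sF\sim e^{\gamma\tau}\bar c\gtrsim e^{\gamma\tau}$. In the limit $\eta\to0$, the forcing \eqref{force} acts on the unstable modes of \eqref{lin}. The solution of \eqref{lin} that vanishes later has size $\gtrsim\bar c\,e^{2\gamma L'}$ at time $\tau-L'$. By Lemma \ref{le:lim} and compactness, there is therefore $L'$ such that $\sN(\tau-L')\ge4L\sF$ whenever $\eta$ is small.

Corollary \ref{co:three} then shows that $\sN(\cdot)$ is multiplied by at least $\frac32$ over each earlier interval of length $L$. So $\sF/\sN\to0$ as $\tau\to\infty$. The two estimates follow from \eqref{dF}, (i) and (ii), applied to $\phi/\sN$. They show that a $d$-dimensional space is arbitrarily close to $\Jc\Ec$, whence $\dim\Ec\ge d$.

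(iv) Along $u^*$, every admissible $\phi$ satisfies $\dist(\phi,\Ec)\lesssim\sF$ in the norm $\sN$. Otherwise there are $\phi_k$ with $\sN=1$, $\dist(\phi_k,\Ec)\ge\frac12$ and $\sF\to0$. They subconverge to some $\phi\in\Ec$ by (i), and then $\phi_k-\phi$ contradicts (i).

So if $\mathbf v=(0,T',x')$ is annihilated by $\Jc\Ec$, then \eqref{dF}, \eqref{force} and $|\ln\mu|\sim\sqrt\tau$ give
$$|d\Fc_\tau(\ub^*)\mathbf v|\lesssim e^{\gamma\tau+C\sqrt\tau}.$$
We now compute this derivative directly. The ratio $\alpha_j/\mu$ does not depend on the $x^i$. Since $\pa_Tw=e^\tau(\pa_\tau w+\frac12\na\cdot(zw))$, we have
$$\pa_T\frac{\alpha_j}\mu=e^\tau\Big(\pa_\tau\frac{\alpha_j}\mu-\frac{I_j}\mu+o(1)\Big).$$
Here $\alpha_j/\mu\to0$ and $I_j\gtrsim\mu$, so the integral over $[\tau-3,\tau-2]$ has size $e^\tau$. Thus $T'=0$. Next, $x'_i$ translates the $i$-th configuration by $-e^{\tau/2}x'_i$, which lies in the range of $\Pi_+$. Thus $x'=0$.
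\end{proof}

\subsection{Conclusion}

\step1{Finite time graphs} Let $\Yc_s\subset\Yc$ be the annihilator of $\Jc\Ec$, and let $\Yc_u$ be a complement, of dimension $d$. Write $\ub-\ub^*=\ub_s+\ub_u$. By Lemma \ref{le:E}(iii), if $\ub\in\Tc_\tau$, $\|\ub-\ub^*\|\le\rho$ and $\tau\ge1/\rho$, then $d\Fc_\tau|_{\Yc_u}$ is invertible and
\begin{equation}\label{slope}
\big\|(d\Fc_\tau|_{\Yc_u})^{-1}\big\|\lesssim e^{-\gamma\tau},\qquad\big\|(d\Fc_\tau|_{\Yc_u})^{-1}d\Fc_\tau|_{\Yc_s}\big\|=o(1)\quad\text{as }\rho\to0 .
\end{equation}
So $\ub\mapsto(\ub_s,\Fc_\tau(\ub))$ is a local diffeomorphism there. Fix $\rho$ small. Starting from $\ub^*$, lift by this map the segments joining $(0,\Fc_\tau(\ub^*))$ to the points of $\{\|\ub_s\|<\rho/4\}\times B_{\eta^2}$. By \eqref{slope}, the lifts have bounded speed and stay within $\rho/2$ of $\ub^*$. They stay in $\Vc_\tau$, which is closed in $\mathcal O$, so they exist on the whole segments. This defines a $C^1$ inverse branch $\Gamma_\tau$, which depends continuously on $\tau\ge1/\rho$.

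\step2{The limit graph} Let $\ub\in\tilde\Wc$ be close enough to $\ub^*$. By Lemma \ref{le:iso}(iii), the identity $\ub=\Gamma_\tau(\ub_s,\Fc_\tau(\ub))$ makes sense for all $\tau\ge1/\rho$. It holds at $\tau=1/\rho$, and the set of $\tau$ where it holds is open and closed. So it always holds, and \eqref{slope} gives
$$\ub=\lim_{\tau\to\infty}\Gamma_\tau(\ub_s,0).$$
Conversely, let $\ub_s$ be small. As $\Yc_u$ is finite dimensional, $\Gamma_\tau(\ub_s,0)$ has cluster points as $\tau\to\infty$. They lie within $2\|\ub_s\|$ of $\ub^*$, and they belong to $\tilde\Wc$ by Lemma \ref{le:iso}. Thus near $\ub^*$, the set $\tilde\Wc$ is a graph over a neighbourhood of $0$ in $\Yc_s$.

By \eqref{slope}, the Lipschitz constant of this graph on a ball tends to zero with the radius. So the graph is strictly differentiable at $\ub^*$. The point $\ub^*\in\tilde\Wc$ was arbitrary, and a map that is strictly differentiable at every point is $C^1$. Hence $\tilde\Wc$ is a $C^1$ submanifold of codimension $d$.

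\step3{Projection} By Lemma \ref{le:E}(iv), the projection $\ub\mapsto u_0$ is injective on $\Yc_s$. It therefore maps a neighbourhood of $\ub^*$ in $\tilde\Wc$ diffeomorphically onto a $C^1$ submanifold of $\Xc_M$, of codimension
$$d-1-2K=N-1+\sum_i\ind Z^i.$$
By Lemma \ref{le:iso}(ii), this submanifold contains every point of $\Wc_\Zb$ close to $u_0^*$. The inverse diffeomorphism gives the $C^1$ dependence of $T$ and of the $x^i$. \qed

\begin{remark}\label{rk:sym}
The proof can be carried out among data invariant under a finite group of isometries, keeping only the invariant modes and parameters. For two colliding bubbles and data even in both variables, the invariant unstable modes are $\alpha_1=\alpha_2$ and the dilation of $Z$. The only parameter is $T$. The codimension is then one.
\end{remark}

\appendix

\section{Continuity of the blowup time}

\begin{lemma}\label{le:T}
If $u^k_0\to u_0$ in $L^1\cap L^\infty$ and $T(u_0)<\infty$, then $T(u_0^k)\to T(u_0)$.
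\end{lemma}

\begin{proof}
Suppose that the $u^k$ exist for a fixed time beyond $T=T(u_0)$. By Lemma \ref{le:atoms}(ii), a blowup point of $u$, say $0$, has mass $8\pi$. Given $\e>0$, there are $\rho,t_1>0$ such that
$$\int_{B_{\rho/2}}u^k\ge7\pi,\qquad\int_{B_{4\rho}}u^k\le8\pi+\e\qquad\text{for }|t-T|\le t_1\text{ and }k\text{ large}.$$
We use the test function $\psi=(1-|x|^2)_+^2$ of \cite{BCKZ}. For $R\ll\rho$, let
$$Y(t)=\max_{|x_0|\le\rho}\int u^k\psi\Big(\frac{x-x_0}R\Big)-8\pi .$$
We claim that $R^2\dot Y\ge Y$ whenever $Y>0$. A maximiser is then interior, and we rescale so that $x_0=0$ and $R=1$. Let $v=u^k\mathbf 1_{B_1}$ have mass $m$ and second moment $I$. Then $Y+I\le m-8\pi\le\e$. Moreover $\int v\na\psi=0$, which gives $|\int vx|\le I$. By \eqref{K4}, diffusion and the self-interaction of $v$ contribute to \eqref{weak} at least
$$\frac1\pi(m-8\pi)(m-2I)-\frac{I^2}\pi\ge2(Y+I).$$
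For $|x|<1<|x'|$ we have $K_\psi=-\na\psi(x)\cdot x'/(2\pi|x'|^2)+O(|x|^2/|x'|^2)$. So the other interactions contribute $O((\e+R^2/\rho^2)I)$, and the claim follows.

At time $T-s$ and with $R=4\sqrt s$, the proof of Proposition \ref{pr:all} gives $Y\ge\mu/3\ge s$ for large $k$. Hence $Y>\e$ after a further time $16s|\ln s|$. For small $s$ this is a contradiction.
\end{proof}

\section{Indices of explicit equilibria}\label{ap:ex}

In complex notation,
$$D^2E(Z)a=\tfrac12a+\overline{Aa},\qquad(Aa)_j=4\sum_{k\ne j}\frac{a_j-a_k}{(Z_j-Z_k)^2}.$$
Since $A$ is symmetric, the eigenvalues of $D^2E(Z)$ are $\frac12\pm\varsigma$, where $\varsigma$ runs over the $N$ singular values of $A$. So for $N\geq2$, the equilibrium $Z$ is nondegenerate exactly when $\varsigma=\frac12$ is simple, and
$$\ind Z=N-2+\#\{\varsigma<\tfrac12\}.$$

On a line, the only equilibrium is $\sqrt8$ times the set of zeros of the Hermite polynomial $H_N$ (Stieltjes). Its singular values are $l/2$ for $0\le l\le N-1$, see \cite{ABCOP}. It is nondegenerate, of index $N-1$.

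The regular $N$-gon has radius $2\sqrt{N-1}$. The matrix $A$ maps the Fourier mode $l$ to a multiple of the mode $l-2$, and as in \cite{Hav} one finds
$$\varsigma=\frac{|(l-2)(N-l)|}{2(N-1)},\qquad1\le l\le N.$$
The polygon is nondegenerate for $N\ne7$. Its index is $2N-3$ for $2\le N\le6$, and $N+2$ for $N\ge8$.

Finally, for $N=3$ the equilibrium equations are $\sum_jZ_j=0$ and $\sum_{k\neq j}(Z_j-Z_k)(\frac16-4|Z_j-Z_k|^{-2})=0$. So three points that are not aligned form an equilateral triangle.

\begin{thebibliography}{99}
\bibitem{ABCOP} S. Ahmed, M. Bruschi, F. Calogero, M. A. Olshanetsky, A. M. Perelomov, Properties of the zeros of the classical polynomials and of the Bessel functions, \emph{Nuovo Cimento B} 49 (1979).
\bibitem{BCKZ} P. Biler, T. Cie\'slak, G. Karch, J. Zienkiewicz, Local criteria for blowup in two-dimensional chemotaxis models, \emph{Discrete Contin. Dyn. Syst.} 37 (2017).
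\bibitem{BDP} A. Blanchet, J. Dolbeault, B. Perthame, Two-dimensional Keller-Segel model: optimal critical mass and qualitative properties of the solutions, \emph{Electron. J. Differential Equations} (2006), no. 44.
\bibitem{BC} F. Buseghin, C. Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller-Segel system, arXiv:2606.20870.
\bibitem{BDPM} F. Buseghin, J. D\'avila, M. del Pino, M. Musso, Existence of finite time blow-up in Keller-Segel system, arXiv preprint (2023).
\bibitem{CL} W. Chen, C. Li, Classification of solutions of some nonlinear elliptic equations, \emph{Duke Math. J.} 63 (1991).
\bibitem{CS} B. Choi, G. Seo, Generic singularity formation in two-dimensional Keller-Segel systems, arXiv:2611.14237.
\bibitem{CGMN1} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Spectral analysis for singularity formation of the two dimensional Keller-Segel system, \emph{Ann. PDE} 8 (2022).
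\bibitem{CGMN2} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller-Segel system, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{CGMN3} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller-Segel system, arXiv:2409.05363.
\bibitem{CGNote} Ibid., Section 1.2, paragraph on codimension-one stability under symmetry.
\bibitem{Hav} T. H. Havelock, The stability of motion of rectilinear vortices in ring formation, \emph{Philos. Mag.} 11 (1931).
\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Singularity patterns in a chemotaxis model, \emph{Math. Ann.} 306 (1996).
\bibitem{LM} J.-L. Lions, B. Malgrange, Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques, \emph{Math. Scand.} 8 (1960).
\bibitem{LSV} S. Luckhaus, Y. Sugiyama, J. J. L. Vel\'azquez, Measure valued solutions of the 2D Keller-Segel system, \emph{Arch. Ration. Mech. Anal.} 206 (2012).
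\bibitem{Miz} N. Mizoguchi, Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{RS} P. Rapha\"el, R. Schweyer, On the stability of critical chemotactic aggregation, \emph{Math. Ann.} 359 (2014).
\bibitem{SSV} Y. Seki, Y. Sugiyama, J. J. L. Vel\'azquez, Multiple peak aggregations for the Keller-Segel system, \emph{Nonlinearity} 26 (2013).
\bibitem{SS} T. Senba, T. Suzuki, Chemotactic collapse in a parabolic-elliptic system of mathematical biology, \emph{Adv. Differential Equations} 6 (2001).
\bibitem{Sim} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\bibitem{Suz1} T. Suzuki, Almost collapse mass quantization in 2D Smoluchowski-Poisson equation, arXiv:1311.5679.
\bibitem{Suz2} T. Suzuki, \emph{Methods of Geometry in the Theory of Partial Differential Equations}, World Scientific, 2024.
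\bibitem{Wei} D. Wei, Global well-posedness and blow-up for the 2-D Patlak-Keller-Segel equation, \emph{J. Funct. Anal.} 274 (2018).
\end{thebibliography}

\end{document}
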